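\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\R{\mathbb R}
\newcommand\F{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fd{\mathfrak d}
\newcommand\fe{\mathfrak e}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fj{\mathfrak j}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fr{\mathfrak r}
\newcommand\fs{\mathfrak s}
\newcommand\fu{\mathfrak u}
\newcommand\fz{\mathfrak z}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

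\title[Polar actions and local polar foliations]
{Polar actions and local polar foliations on compact and noncompact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a polar foliation of an open subset of a nonnegatively curved
symmetric space is locally a product of a hyperpolar foliation, a foliation by
points and polar foliations on spaces of rank one. We prove the corresponding
result for polar actions on symmetric spaces of noncompact type: up to orbit
equivalence, every such action is the canonical extension of a product of a
hyperpolar action, a trivial action and polar actions on spaces of rank one.
The proofs do not use any classification of symmetric spaces or of their
isometric actions.
\end{abstract}

\maketitle

\section*{Introduction}

We determine how the sections of polar actions and foliations on symmetric
spaces can fail to be flat. A proper isometric action is \emph{polar} if some
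complete connected totally geodesic submanifold, a \emph{section}, meets all
orbits and is perpendicular to them. It is \emph{hyperpolar} if its sections are
flat. By a \emph{local polar foliation} of a Riemannian manifold we mean a
regular Riemannian foliation of a connected open subset whose normal
distribution is integrable. The integral manifolds are then totally geodesic
and are again called sections. Such a foliation need not extend to the whole
manifold. Our first main result is the following.

\begin{theorem}\label{ThmLocal}
Let $\F$ be a local polar foliation of a simply connected symmetric space $M$
of nonnegative curvature. Then $M=M_0\times M_1\times\dots\times M_l$ and $\F$
is locally a product of local polar foliations $\F_i$ of the factors $M_i$,
where:
\begin{enumerate}
\item the sections of $\F_0$ are flat;
\item for $i\ge1$, the space $M_i$ is irreducible, and either $\F_i$ is the
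foliation by points, or $M_i$ has rank one and the sections of $\F_i$ have
constant curvature.
\end{enumerate}
\end{theorem}

Biliotti~\cite{biliotti} conjectured that nontrivial polar actions on
irreducible compact symmetric spaces of higher rank are hyperpolar. Kollross
proved this for spaces of type~I in~\cite{polar} and for the exceptional compact
Lie groups in~\cite[Theorem~1]{exceptional}. The proof was completed by Kollross
and Lytchak~\cite{kl}, and Kramer and Lytchak~\cite{krl} treated reducible
spaces. For singular Riemannian foliations defined on all of $M$, the splitting
is due to Lytchak~\cite{lytchak}, except for factors of codimension two, which
were settled recently by Wiesendorf~\cite{wiesendorf}. All these proofs use the
global structure of the action or foliation. Theorem~\ref{ThmLocal} shows that
the obstruction is local. It applies, for example, near any submanifold with
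flat normal bundle and totally geodesic sections
\cite[Proposition~2.2]{hlo}, and so to all isoparametric submanifolds in the
sense of~\cite{hlo}. For the latter, the case of a product of two space forms is
studied in~\cite{cly}.

For spaces $M=G/K$ of noncompact type the analogue of Biliotti's conjecture is
false \cite[Proposition~4.2]{bdt}. Let $Q=L\ltimes U$ be a parabolic subgroup of
$G$, where $U$ is the unipotent radical and $L$ is invariant under the Cartan
involution at $o\in M$; we allow $Q=G$. The totally geodesic submanifold
$L\cdot o$ meets each $U$-orbit exactly once, and orthogonally. If
$H'\subseteq L$ acts polarly on $L\cdot o$, then $H'U$ acts polarly on $M$ with
the same section. This is called the \emph{canonical extension},
cf.~\cite{bdt}, \cite{dv}. Our second main result says that it accounts for all
counterexamples.

\begin{theorem}\label{ThmNoncompact}
Let $M$ be a symmetric space of noncompact type, let $G$ be the identity
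component of its isometry group, and let $H\subseteq G$ be a closed connected
subgroup acting polarly. Then there are a parabolic subgroup $Q=L\ltimes U$
containing $H$, a splitting $L\cdot o=M_0\times M_1\times\dots\times M_l$, and
commuting closed connected subgroups $H_i\subseteq L$, with $H_i$ acting only on
the factor $M_i$, such that $H$ has the same orbits as $H_0H_1\cdots H_l\,U$
and:
\begin{enumerate}
\item the action of $H_0$ on $M_0$ is hyperpolar;
\item for $i\ge1$, the space $M_i$ is irreducible, and either $H_i$ is trivial,
or $M_i$ has rank one and $H_i$ acts on it polarly with sections of constant
curvature.
\end{enumerate}
\end{theorem}

Conversely, every group of this form acts polarly. Thus the classification of
polar actions on spaces of noncompact type is reduced to hyperpolar actions and
to spaces of rank one. Earlier results in higher rank concern actions with a
fixed point~\cite{dk}, reductive algebraic subgroups~\cite{duality}, and
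homogeneous foliations of codimension two~\cite{dl1}. That sections have
constant curvature in rank one was shown by D\'iaz-Ramos and
Lorenzo-Naveiro~\cite{dl2}, who point out the lack of known restrictions on
sections in general.

Since a proper parabolic subgroup fixes a point at infinity, the two theorems
have the following consequence.

\begin{corollary}
Let $M$ be an irreducible symmetric space of rank at least two.
\begin{enumerate}
\item If $M$ is of compact type, then every local polar foliation with leaves of
positive dimension has flat sections. So does every isoparametric submanifold of
positive dimension, complete or not.
\item If $M$ is of noncompact type, then a nontrivial polar action of a closed
connected group of isometries is hyperpolar or fixes a point at infinity.
\end{enumerate}
\end{corollary}

We do not know whether Theorem~\ref{ThmNoncompact} extends to inhomogeneous
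foliations, and we do not treat spaces having factors of both positive and
negative curvature.

Notation and the results we quote are collected in Section~\ref{Prelim}.
Theorem~\ref{ThmLocal} is proved in Section~\ref{Local}. The proof of
Theorem~\ref{ThmNoncompact} occupies Sections~\ref{Limits}--\ref{Extensions}. We
first move the group to infinity along a generic geodesic in a section, then
read off the section from the limit, and finally recover the parabolic subgroup.

\section{Preliminaries}\label{Prelim}

Let $M=G/K$ be a simply connected symmetric space which has nonnegative
curvature or is of noncompact type. Here $G$ is the transvection group, $K$ is
the stabilizer of $o$, and $\fg=\fk\oplus\fp$ is the decomposition given by the
involution $\theta$. The curvature tensor is $R(X,Y)Z=-[[X,Y],Z]$. Let $B$ be the
$\Ad(G)$- and $\theta$-invariant nondegenerate symmetric form on $\fg$ which
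restricts to the metric on $\fp$. We use the inner product
$\ip{X}{Y}=B(X,Y)$ in the case of nonnegative curvature and
$\ip{X}{Y}=-B(X,\theta Y)$ in the noncompact case.

\paragraph{\bf Notation.}
The symbol $\perp$ refers to $B$, and $\ominus$ to $\ip{\cdot}{\cdot}$. We write
$\fz(Z)$ for the centralizer of $Z$ in $\fg$. Elements of $\fg$ are regarded as
Killing fields; the value of $X$ at $g\cdot o$ corresponds to the
$\fp$-component of $\Ad(g^{-1})X$. A subspace of $\fg$ \emph{projects onto}
$V\subseteq\fp$ if the $\fp$-components of its elements form $V$.

Let $\Sigma$ be a complete totally geodesic submanifold through $o$. Write
$\nu=T_o\Sigma=\nu_0\oplus\nu_1\oplus\dots\oplus\nu_l$, where $\nu_0$ is flat and
the other summands are irreducible and non-flat. The algebras
$\fs_i=\nu_i\oplus[\nu_i,\nu_i]$, $i\ge1$, are semisimple and commute with each
other and with $\nu_0$. Put
\[
\fs=\fs_1\oplus\dots\oplus\fs_l,\qquad \fr=\nu_0\oplus\fs,\qquad
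W=\fr^\perp,\qquad V=W\cap\fp .
\]
Then $\fg=\fr\oplus W$ is a $\theta$-invariant decomposition of $\fr$-modules.
The fields in $\fr$ are tangent to $\Sigma$, and $W$ consists of the Killing
fields which are normal to $\Sigma$ at all of its points. We call a subspace
$E\subseteq W$ \emph{isotropic for} $Z\subseteq\fr$ if $B([Z,E],E)=0$.

\begin{proposition}[Wilking {\cite[Corollary~10]{wilking}}]\label{PropWilking}
Let $\gamma\colon\R\to M$ be a geodesic in an $n$-manifold of nonnegative
curvature. Let $\Lambda$ be an $(n-1)$-dimensional space of normal Jacobi fields
along $\gamma$ with $\ip{J_1'}{J_2}=\ip{J_1}{J_2'}$ for all
$J_1,J_2\in\Lambda$. Then $\Lambda$ is the direct sum of its parallel fields and
the span of those of its fields which vanish somewhere.
\end{proposition}

The two summands are pointwise orthogonal, since $\ip{J_1}{J_2}$ is constant if
$J_1\in\Lambda$ is parallel and $J_2\in\Lambda$. We also use the theorem of
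Iwahori~\cite{iwahori} that an irreducible symmetric space containing a totally
geodesic hypersurface has constant curvature. Finally, a real linear group is
\emph{triangular} if it is upper triangular in some basis.

\begin{proposition}[Mostow~\cite{mostow}, Vinberg~\cite{vinberg}]\label{PropTri}
In the identity component of a real linear algebraic group, the maximal
connected triangular subgroups are closed, cocompact and conjugate. In a
semisimple group they are the subgroups $AN$ of the Iwasawa decompositions.
\end{proposition}

\section{Foliations on spaces of nonnegative curvature}\label{Local}

Let $\F$ be as in Theorem~\ref{ThmLocal}, let $o$ be a point of its domain, and
let $\Sigma$ be the complete extension of the section through $o$. Then $V$ is
the tangent space of the leaf; we denote its shape operators by $A_v$,
$v\in\nu$. Basic normal fields are parallel along the leaves, so the normal
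bundle is flat and the Ricci equation reads
\begin{equation}\label{Ricci}
[A_v,A_w]=\ad([v,w])|_V\qquad(v,w\in\nu).
\end{equation}
Assume $l\ge1$. Let $S_1\subseteq G$ be the connected subgroup with Lie algebra
$\fs_1$ and let $\Sigma_1=S_1\cdot o$. The next lemma replaces the foliation by
Killing fields, which are defined along all of $\Sigma_1$.

\begin{lemma}\label{LmKilling}
There is a linear map $\varphi\colon V\to\fk\cap[\fs_1,W]$ such that
$[v,\varphi X]=A_vX$ for $v\in\nu_1$, $X\in V$. The space
$E=\{X+\varphi X\mid X\in V\}$ is isotropic for $\fs_1$.
\end{lemma}

\begin{proof}
Let $c$ be a curve in the leaf with $c'(0)=X$. Extend each $v\in\nu_1$ to a basic
field along $c$ and carry it back to $o$ by parallel translation in $M$. This
defines linear isometric embeddings $f_t\colon\nu_1\to\fp$ with
$\dot f_0(v)=-A_vX$. They preserve the curvature tensor, because the sections
are totally geodesic and are locally isometric to the local leaf space. For a
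Lie triple system $\mu\subseteq\fp$, the algebra $[\mu,\mu]$ acts faithfully on
$\mu$, since $\ip{z}{[x,y]}=\ip{[z,x]}{y}$. Hence $f_t[v,w]=[f_tv,f_tw]$ extends
$f_t$ to a homomorphism $\fs_1\to\fg$ commuting with $\theta$. Its derivative
$\dot f_0$ is a cocycle with values in $W$. By Whitehead's lemma,
$\dot f_0(x)=[\varphi X,x]$ for a unique $\varphi X\in[\fs_1,W]$. By uniqueness,
$\varphi X$ is fixed by $\theta$ and linear in $X$.

For $v,w\in\nu_1$ and $z=[v,w]$ we now have
\begin{align*}
\ip{[v,X+\varphi X]}{Y+\varphi Y}&=-\ip{X}{A_vY}+\ip{A_vX}{Y}=0,\\
\ip{[z,X+\varphi X]}{Y+\varphi Y}&=\ip{[z,X]}{Y}-\ip{[A_v,A_w]X}{Y}=0.
\end{align*}
In the second line we used $[z,\varphi X]=[v,A_wX]-[w,A_vX]$ and~\eqref{Ricci}.
\end{proof}

\begin{lemma}\label{LmZeros}
Let $g\in S_1$ and assume that $Z=\Ad(g^{-1})E\cap\fk$ is nonzero. Then $Z$ has a
basis each of whose elements commutes with a hyperplane of $\nu_1$, and
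$\Sigma_1$ has constant curvature.
\end{lemma}

\begin{proof}
The space $\Ad(g^{-1})E$ is isotropic for $\fs_1$ and has the same dimension
as~$V$. Let $Z'$ be the orthogonal complement in $V$ of its projection to $\fp$,
so that $\dim Z'=\dim Z$. Put $B_vJ=[v,J]$ for $v\in\nu_1$, $J\in Z$. Isotropy for
$v$ shows that $B_v$ maps $Z$ to $Z'$, and isotropy for $[v,w]$ gives
$B_v^*B_w=B_w^*B_v$.

Choose $u\in\nu_1$ with $\exp(u)\cdot o=g^{-1}\cdot o$. If $J\in Z$ commutes with
$u$, then $J$ vanishes at $g^{-1}\cdot o$. So $\Ad(g)J\in E$ vanishes at $o$, and
$J=0$. Thus $B_u\colon Z\to Z'$ is bijective. The operators $C_v=B_vB_u^{-1}$
satisfy $C_u=1$ and $C_v^*C_w=C_w^*C_v$, so they are symmetric and commute.
Therefore $Z$ has a basis of elements $J$ with $[v,J]=\lambda_J(v)[u,J]$ for
nonzero linear forms $\lambda_J$. The kernel of $\lambda_J$ is the centralizer of
$J$ in $\nu_1$, hence a Lie triple system of codimension one, and Iwahori's
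theorem applies.
\end{proof}

\begin{proposition}\label{PropFactor}
There is an irreducible de Rham factor of $M$ whose tangent space $\fp_1$
contains $\nu_1$ and is orthogonal to $\nu\ominus\nu_1$. Either $\fp_1=\nu_1$, or
this factor has rank one and $\Sigma_1$ has constant curvature.
\end{proposition}

\begin{proof}
Let $E'$ be the span of the fields in $E$ which vanish somewhere on $\Sigma_1$.
Let $V'\subseteq V$ be its projection to $\fp$ and put $D=V\ominus V'$. If
$E'\ne0$, then by Lemma~\ref{LmZeros} the space $\Sigma_1$ is covered by a round
sphere and $E'$ is spanned by fields vanishing on great hyperspheres. A great
hypersphere meets every great circle. So in all cases, for each nonzero
$v\in\nu_1$, the space $E'$ is spanned by the fields in $E$ which vanish
somewhere on $\gamma(t)=\exp(tv)\cdot o$.

Along $\gamma$, the field $X+\varphi X$ is the Jacobi field normal to $\Sigma$
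with initial data $(X,-A_vX)$. It is parallel if and only if $[v,X]=0$. Indeed,
this condition is necessary by the Jacobi equation, and it implies
$\ip{A_vX}{Y}=\ip{X}{[v,\varphi Y]}=0$ for all $Y\in V$. Apply
Proposition~\ref{PropWilking} to the sum of $E|_\gamma$ and the space of normal
Jacobi fields which are tangent to $\Sigma$ and vanish at $o$. We obtain
\begin{equation}\label{Kernel}
\fz(v)\cap V=D\qquad\text{for all nonzero }v\in\nu_1 .
\end{equation}
In particular $P=(\nu\ominus\nu_1)\oplus D$ commutes with $\fs_1$. Put
$\fp_1=\nu_1\oplus V'$, so that $\fp=\fp_1\oplus P$.

Assume $E'\neq0$. Then $\Sigma_1$ has constant curvature, and \eqref{Kernel}
gives
\begin{equation}\label{Kernel2}
\fz(v)\cap\fp=\R v\oplus P\qquad\text{for all nonzero }v\in\nu_1 .
\end{equation}
Let $Y\in P$ and let $J\in\Ad(g^{-1})E\cap\fk$ be a basis element as in
Lemma~\ref{LmZeros}. It commutes with some nonzero $v\in\nu_1$, so
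$[Y,J]\in\R v\oplus P$ by~\eqref{Kernel2}. Now $[Y,J]$ is orthogonal to $v$, as
$[Y,v]=0$. It is also orthogonal to $P$, because $[P,P]$ lies in
$\fk\cap\fz(\fs_1)$, which is orthogonal to $E$ and fixed by $S_1$. Hence
$[Y,J]=0$. As $Y$ is fixed by $S_1$, it follows that $[P,E']=0$. Taking
$\fk$-components we get $[P,V']=0$.

So $[\fp_1,P]=0$ in all cases, and $\fp_1$ is tangent to a direct factor of $M$.
If $E'=0$, then $\fp_1=\nu_1$. Otherwise $\R v$ is maximal abelian in $\fp_1$
by~\eqref{Kernel2}, so the factor has rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmLocal}]
The sections are locally isometric to each other, so their non-flat parts form a
smooth distribution. By Proposition~\ref{PropFactor}, this distribution is at
each point the direct sum of its intersections with the irreducible de Rham
factors of $M$. The dimensions of these intersections are upper semicontinuous
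and have constant sum, so they are constant. Let $M_1,\dots,M_l$ be the factors
for which the intersection is nonzero and let $M_0$ be the product of the
remaining factors. Then the normal distribution of $\F$ is
$\cH_0\oplus\dots\oplus\cH_l$ with $\cH_i\subseteq TM_i$, where $\cH_0$ is the flat
part. The tangent distribution of $\F$ splits accordingly.

Let $\xi$ be a local field in $\cH_i$ and let $Y$ be tangent to $M_j$, $j\neq i$.
We claim that $\nabla_Y\xi$, which is tangent to $M_i$, lies in $\cH_i$. If $Y$ is
normal to $\F$, this holds because sections are totally geodesic. If $Y$ is
tangent to $\F$, then $\ip{\nabla_Y\xi}{X}=\ip{\nabla_X\xi}{Y}=0$ for all
$X\in TM_i\ominus\cH_i$, by the symmetry of the shape operator. Thus $\cH_i$ is
locally the pullback of a distribution on $M_i$, and $\F$ is locally a product.
The assertions on the factors are those of Proposition~\ref{PropFactor}.
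\end{proof}

\paragraph{\bf Remark.}
For global foliations with spherical sections, Liu and Radeschi
\cite[Lemma~4.2]{lr} showed that $A_v$ vanishes on $\fz(v)\cap V$, using the
periodicity of horizontal geodesics. Wiesendorf~\cite{wiesendorf} deduced
\eqref{Kernel} in codimension two from this and the Ricci equation. Totally
geodesic hypersurfaces of sections were used in~\cite{polar}, and Wilking's
results were first applied to this problem in~\cite{lytchak}.

\section{Limits of polar actions}\label{Limits}

From now on $M$, $G$ and $H$ are as in Theorem~\ref{ThmNoncompact}. We identify
$G$ with the identity component of the real algebraic group
$\operatorname{Aut}(\fg)$. A point is \emph{regular} if its orbit has maximal
dimension. Let $\Sigma$ be a section and let $o\in\Sigma$ be regular. Then
$\fh\subseteq W$; this is the usual polarity criterion, cf.~\cite{bdt}. In
particular $\fh$ is isotropic for $\fr$, since
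$B([\fr,\fh],\fh)=B(\fr,[\fh,\fh])=0$.

We replace $H$ by the identity component of the group of all elements of $G$
which preserve every $H$-orbit. This does not change the orbits, and afterwards
\begin{equation}\label{Full}
\fh\text{ is the largest $\Ad(H)$-invariant subspace of }W.
\end{equation}
Indeed, a field in such a subspace is normal to all sections, hence tangent to
all regular orbits. Its flow preserves these orbits, and by continuity all
orbits.

Let $\fc=\fk\cap\fz(\fr)\subseteq W$. At the regular point $o$, the isotropy
algebra acts trivially on the normal space $\nu$. Therefore
\begin{equation}\label{Dim}
\fh\text{ projects onto }V,\qquad \fh\cap\fk=\fh\cap\fc,\qquad
\dim\fh=\dim V+\dim(\fh\cap\fc).
\end{equation}
Let $S\subseteq G$ be the connected subgroup with Lie algebra $\fs$. For $g\in S$,
the group $gHg^{-1}$ also has $\Sigma$ as a section and satisfies~\eqref{Full}.
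The point $o$ is regular for it when $g$ lies in an open dense subset of $S$.

Let $\fa_\fs$ be maximal abelian in $\fs\cap\fp$ and put
$\fa=\nu_0\oplus\fa_\fs$. Choose $v_\fs\in\fa_\fs$ and $v_0\in\nu_0$ which separate
the weights of $\fa_\fs$ and of $\nu_0$, respectively, on the exterior algebra
$\Lambda\fg$. Put $v=v_\fs+\varepsilon v_0$, with $\varepsilon>0$ so small that $v$
orders the weights of $\fa$ on $\Lambda\fg$ lexicographically, first by $v_\fs$
and then by $v_0$. Let $\fg^+$ and $\fg^-$ be the sums of the eigenspaces of
$\ad v$ for positive and negative eigenvalues, and let $\fn_\fs=\fs\cap\fg^+$. As
$\fs$ has no compact ideals, it is generated by $\fn_\fs$ and $\theta\fn_\fs$.

For a subspace $Z\subseteq\fg$ let
\[
Z_\infty=\lim_{t\to\infty}\Ad(\exp tv)Z .
\]
This space is $\fa$-invariant. Its $\ad v$-eigenvectors are the \emph{leading
terms} of the elements of $Z$, that is, their nonzero components of highest
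eigenvalue. If $Z$ normalizes $Z'$, then $Z_\infty$ normalizes $Z'_\infty$. Let
$d(Z)$ be the trace of $\ad v$ on $Z_\infty$. We call $Z$ \emph{generic} if
$d(Z)\ge d(\Ad(g)Z)$ for all $g\in S$. The following lemma is modelled on
Galligo's theorem that generic initial ideals are fixed by a Borel subgroup.

\begin{lemma}\label{LmGeneric}
Let $Z\subseteq\fg$ be a subspace.
\begin{enumerate}
\item $\Ad(g)Z$ is generic for all $g$ in an open dense subset of $S$.
\item If $Z$ is generic, then $\fn_\fs$ normalizes $Z_\infty$. If moreover $\fs$
normalizes $Z_\infty$, then $\fs$ normalizes $Z$.
\item Let $\fg=\fg'\oplus\fg''$ be an $\fr$-invariant decomposition. If
$Z=(Z\cap\fg')\oplus(Z\cap\fg'')$ is generic, then so are both summands.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\Lambda^{\dim Z}\fg$ represent $Z$. Then $Z_\infty$ is represented by the
leading term $z_\infty$ of $z$, whose eigenvalue is $d(Z)$. Let $Y$ be the
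$\fr$-module generated by $z$ and let $Y'$ be the highest eigenspace of $v$
in~$Y$. Since $\nu_0$ acts on $Y'$ by scalars, the $Y'$-component of $gz$ is a
nonzero analytic function of $g\in S$. It is nonzero at $g$ exactly when
$\Ad(g)Z$ is generic. This proves (1), and (3) follows from (1) because $d$ is
additive.

If $Z$ is generic, then $z_\infty\in Y'$ is annihilated by $\fn_\fs$. If $\fs$
normalizes $Z_\infty$, it annihilates $z_\infty$. By the choice of $v$, the
highest eigenvalue of $v_\fs$ on $Y$ is then zero. Having trace zero, $v_\fs$
annihilates $Y$, and so does the ideal it generates, which is $\fs$.
\end{proof}

Define
\[
E=\{X\in W\mid B([\fr,X],\fh)=0\}\supseteq\fh+\fc .
\]
After conjugating $H$ by an element of $S$, we may and do assume that \emph{$o$
is regular and $\fh$ and $E$ are generic}. The conjugates $gHg^{-1}$, for $g$ in
an open dense subset of $S$, satisfy the same assumptions.

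\begin{lemma}\label{LmE}
\begin{enumerate}
\item The space $E$ is isotropic for $\fr$ and is invariant under the projection
of $\fg$ onto $\fz(\nu_0)$ along $[\nu_0,\fg]$.
\item We have $E=\fh+\fc$ and $E_\infty\cap\fk=\fc$, and $E_\infty$ projects
onto~$V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W_0=W\cap\fz(\fa)$ and $V_0=V\cap\fz(\fa)$. The form $B([v,X],Y)$ is
symplectic on $W/W_0$. This space has dimension $2\dim(V/V_0)$, because $\theta$
interchanges opposite weights. The image of $\fh$ is isotropic and projects onto
$V/V_0$, so it is Lagrangian. Hence
\begin{equation}\label{Lagr}
\fh+W_0=\{X\in W\mid B([v,X],\fh)=0\},\qquad
\dim(\fh\cap W_0)=\dim V_0+\dim(\fh\cap\fc).
\end{equation}
In particular $E\subseteq\fh+W_0$, so $E$ is isotropic for $\fa$.

Choose $A\in\nu_0$ with $\fz(A)=\fz(\nu_0)$. Let $T$ be the endomorphism of $W$
which is zero on $W_0$ and equals $(\ad v)^{-1}\ad A$ on $[v,W]$. We have
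$B([v,TX],\fh)=B([A,X],\fh)=0$ for $X\in\fh+W_0$. So $T$ preserves $\fh+W_0$
by~\eqref{Lagr}. Since $T$ is diagonalizable with kernel $W\cap\fz(\nu_0)$, the
projection $\pi$ in the statement is, on $W$, a polynomial in $T$. Hence
$B([\fa,\pi E],\fh)=0$.

Both conclusions also hold with $\Ad(g)\fa$ in place of $\fa$ whenever $g\in S$
and $g\cdot o$ is regular. These subspaces span $\fr$, which proves (1).

(2) The space $E_\infty$ contains $\fc$, is isotropic for $\fr$ and is normalized
by $\fa\oplus\fn_\fs$. Let $X\in E_\infty\cap\fk$. Its weight components
$X_\lambda$ and $X_{-\lambda}=\theta X_\lambda$ lie in $E_\infty$, so
\[
0=B([v,X_\lambda],\theta X_\lambda)=-\lambda(v)\,|X_\lambda|^2 .
\]
Thus $X$ commutes with $\fa$. For $Y\in\fn_\fs$ we have $[Y,X]\in E_\infty$, and
therefore
\[
0=B([\theta Y,X],[Y,X])=-|[Y,X]|^2 .
\]
So $X$ commutes with $\fn_\fs$ and $\theta\fn_\fs$, and $X\in\fc$. It follows that
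$\dim E\le\dim V+\dim\fc$, with equality only if $E_\infty$ projects onto $V$.
By~\eqref{Dim}, the right hand side is $\dim(\fh+\fc)$.
\end{proof}

We next show that the orbits do not collapse when $\fh$ is replaced
by~$\fh_\infty$.

\begin{lemma}\label{LmNoCollapse}
We have $E\cap\fg^-\subseteq\fh$. The subalgebra $\fh_\infty$ projects onto $V$,
and $\fh_\infty\cap\fz(\fa)=\fh\cap\fz(\fa)$.
\end{lemma}

\begin{proof}
Let $C$ be the centralizer of $\fr$ in $K$ and let $\fe$ be the normalizer of
$\fh$ in $\fc\oplus\fg^-$. It is the Lie algebra of an algebraic subgroup of
$C\ltimes\exp\fg^-$. By the Levi decomposition and the conjugacy of maximal
compact subgroups,
\[
\fe=\fc'\oplus(\fe\cap\fg^-),\qquad \fc'\subseteq\Ad(n)\fc\quad\text{for some }
n\in\exp\fg^- .
\]

We claim that $\fc'\subseteq\fh$. Let $X\in\fc'$. Its $\fr$-component $X_\fr$ lies
in $\fg^-$, so it is nilpotent. As $X$ normalizes $\fh$, we have
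$\Ad(H)X\subseteq X+\fh\subseteq X_\fr+W$. The field $X$ vanishes at $n\cdot o$.
Choose $h\in H$ with $x=hn\cdot o\in\Sigma$. Then $\Ad(h)X$ vanishes at $x$, and so
does its part $X_\fr$ tangent to $\Sigma$. Elements of an isotropy algebra are
semisimple, so $X_\fr=0$. Thus $\Ad(H)X\subseteq W$, and $X\in\fh$
by~\eqref{Full}.

Let $\gamma(t)=\exp(-tv)\cdot o$. Since $E=\fh+\fc$ and $E_\infty$ projects onto
$V$, there is $\delta>0$ such that, for large $t$, all points of $\Sigma$ within
distance $\delta$ of $\gamma(t)$ are regular. The distance from $n\gamma(t)$ to
$\gamma(t)$ tends to zero. A shortest geodesic from $\gamma(t)$ to the orbit of
$n\gamma(t)$ is normal to the orbits, so it lies in $\Sigma$. Hence $n\gamma(t)$ is
regular for large $t$. All fields in $\fc'\subseteq\fh$ vanish at this point, so
$\dim\fc'\le\dim(\fh\cap\fc)$.

The projection of $\fe$ to $\fc$ along $\fg^-$ has dimension $\dim\fc'$ and
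contains $\fh\cap\fc$. It therefore equals $\fh\cap\fc$, and we conclude that
\[
\fh\cap(\fc\oplus\fg^-)=(\fh\cap\fc)\oplus(\fh\cap\fg^-).
\]
This gives $E\cap\fg^-\subseteq\fh$ and $\fh_\infty\cap\fc=\fh\cap\fc$. By
Lemma~\ref{LmE}, $\fh_\infty\cap\fk=\fh\cap\fc$, so $\fh_\infty$ projects onto $V$
by~\eqref{Dim}. Finally, $\fh_\infty\cap\fz(\fa)$ contains $\fh\cap\fz(\fa)$ and
has dimension at most $\dim V_0+\dim(\fh\cap\fc)$. The two spaces agree
by~\eqref{Lagr}.
\end{proof}

\section{Sections of actions on noncompact spaces}\label{Sections}

\begin{lemma}\label{LmIwasawa}
There is an Iwasawa decomposition $\fg=\fk\oplus\tilde\fa\oplus\fn$ with
$\fa\subseteq\tilde\fa$ such that $\tilde\fa\oplus\fn$ normalizes $\fh_\infty$ and
$\fn=\fj\oplus\fn_\fs$, where $\fj=\fn\cap\fh_\infty=\fn\cap W$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LmGeneric}, $\fb=\fh_\infty\oplus\fa\oplus\fn_\fs$ is a subalgebra
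containing $\fh_\infty$ as an ideal. By Lemma~\ref{LmNoCollapse}, it projects onto
$V\oplus\nu=\fp$. So the connected group of its algebraic hull $\bar\fb$ acts
transitively on $M$, and is cocompact in $G$. Let $T$ be a maximal connected
triangular subgroup of this group containing $\exp(\fa\oplus\fn_\fs)$. By
Proposition~\ref{PropTri}, $T$ is cocompact in $G$ and lies in a group $AN$. Since
$AN/T$ is compact and diffeomorphic to a Euclidean space, $T=AN$. All such groups
are conjugate under $K$, so the Lie algebra of $T$ is $\tilde\fa\oplus\fn$ with
$\tilde\fa\subseteq\fp$.

Now $\fa\subseteq(\tilde\fa\oplus\fn)\cap\fp=\tilde\fa$ and
$\fn_\fs=[\fa,\fn_\fs]\subseteq\fn$. Normalizers are algebraic, so $\bar\fb$
normalizes $\fh_\infty$. By Chevalley's theorem on algebraic hulls,
$\fn\subseteq[\bar\fb,\bar\fb]=[\fb,\fb]\subseteq\fh_\infty\oplus\fn_\fs$. The
assertion follows, since $\fh_\infty\subseteq W$ and $\fn_\fs\subseteq\fr$.
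\end{proof}

Thus $\fj$ is an ideal of $\tilde\fa\oplus\fn$. Since $\ad\tilde\fa$ consists of
symmetric operators, it preserves $\fn_\fs=\fn\ominus\fj$ and hence $\fs$. Let
$\fg_\beta$ be the root spaces of $\tilde\fa$, let $H_\beta\in\tilde\fa$ be the
root vectors and let $\Delta$ be the set of simple roots defined by $\fn$. We call
$\beta$ a \emph{root of $\fs$} if $\fs_\beta=\fs\cap\fg_\beta$ is nonzero. In this
case $H_\beta\in[\fs_\beta,\theta\fs_\beta]$ lies in $\fa_\fs$, so these roots form
the restricted root system of $\fs$.

Let $\Phi\subseteq\Delta$ consist of the simple roots which are roots of $\fs$.
Let $\fg_\Phi$ be the semisimple subalgebra generated by the $\fg_{\pm\alpha}$,
$\alpha\in\Phi$. Its simple ideals $\fg_i$ correspond to the connected components
$\Phi_i$ of $\Phi$.

\begin{proposition}\label{PropSections}
We have $\fs\subseteq\fg_\Phi$, and $\fa_\fs$ is spanned by the $H_\alpha$,
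$\alpha\in\Phi$. After renumbering, $\fs_i=\fs\cap\fg_i$. For each $i$, either
$\fs_i=\fg_i$, or $\Phi_i$ is a single root and $\nu_i$ has constant curvature.
\end{proposition}

\begin{proof}
If a positive root $\beta$ is not simple, then $\fg_\beta$ is spanned by the
spaces $[\fg_{\beta_1},\fg_{\beta_2}]$, where $\beta_1,\beta_2$ are positive and
$\beta_1+\beta_2=\beta$. If $\beta_1$ or $\beta_2$ is not a root of $\fs$, this
bracket lies in the ideal $\fj$. Hence a positive root of $\fs$ which is not
simple is a sum of two positive roots of $\fs$. By induction it is a sum of
elements of $\Phi$. So $\Phi$ is a system of simple roots for $\fs$, and the first
three assertions follow.

Assume $\fs_i\ne\fg_i$. Then there are $\alpha\in\Phi_i$ and a nonzero
$Y\in\fg_\alpha\cap\fj$. Suppose that $\fs$ has a root $\beta$ such that
$\ip{\beta}{\alpha}>0$ and $\beta-\alpha$ is a positive root of $\fg$. Choose a
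nonzero $Z\in\fs_\beta$. The vector $\theta Y$ has negative weight for the
$\mathfrak{sl}_2$-triple generated by $Z$ and $\theta Z$, so $Y'=[Z,\theta Y]$ is
nonzero. It lies in $\fn\cap W=\fj$. Hence $[Y,Y']\in\fj$ is orthogonal to $Z$,
which contradicts
\[
\ip{[Y,Y']}{Z}=-\ip{Y'}{[\theta Y,Z]}=|Y'|^2 .
\]
So there is no such $\beta$. If $\Phi_i$ contained a neighbour of $\alpha$, its
reflection in $\alpha$ would be such a root; so would $2\alpha$, if it were a root
of $\fs$. Thus $\Phi_i=\{\alpha\}$ and the only roots of $\fs_i$ are $\pm\alpha$.
This means that $\nu_i$ has constant curvature.
\end{proof}

\section{Canonical extensions}\label{Extensions}

It remains to pass from $\fh_\infty$ back to $\fh$. Put
$\hat\fa=\tilde\fa\ominus\fa$. By Proposition~\ref{PropSections},
$\nu_0\oplus\hat\fa$ is the common kernel of the roots in $\Phi$, and it commutes
with $\fr$. Its centralizer $\fl_\Phi$ is the Levi factor of the standard
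parabolic subalgebra $\fl_\Phi\oplus\fu_\Phi$ belonging to $\Phi$. As
$\fr\subseteq\fl_\Phi$, we have $\fu_\Phi\subseteq\fj$.

\begin{lemma}\label{LmSplit}
The space $E$ is invariant under the projection of $\fg$ onto $\fl_\Phi$ along
$\fu_\Phi\oplus\theta\fu_\Phi$. Moreover,
$\fj\cap\fg_\Phi\subseteq(\fh\cap\fl_\Phi)_\infty$.
\end{lemma}

\begin{proof}
Let $A\in\hat\fa\subseteq V$. Since $\fh_\infty$ projects onto $V$ and is
$\tilde\fa$-invariant, it contains an element $A+Y$ with
$Y\in\fk\cap\fz(\tilde\fa)$. By Lemma~\ref{LmNoCollapse}, $A+Y\in\fh$. The operator
$\ad A$ is the hyperbolic part of $\ad(A+Y)$, so it preserves $\fh$. Hence the
projection $\hat\pi$ onto $\fz(\hat\fa)$ along $[\hat\fa,\fg]$ preserves $\fh$. It
also preserves $\fc$, because it commutes with $\theta$ and $\ad\fr$. So it
preserves $E=\fh+\fc$, and the first assertion follows from Lemma~\ref{LmE}~(1).

Since $\hat\pi\fc\subseteq\fl_\Phi$, applying $\hat\pi$ also shows that
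$E\cap\fl_\Phi=(\fh\cap\fl_\Phi)+(\fc\cap\fl_\Phi)$. The space $\fj\cap\fg_\Phi$ is
$\fa$-invariant and is contained in $E_\infty\cap\fl_\Phi=(E\cap\fl_\Phi)_\infty$.
It lies in $\fg^+$, since $\alpha(v)>0$ for $\alpha\in\Phi$. Adding an element of
$\fc$ to a vector does not change a leading term in $\fg^+$. This proves the
second assertion.
\end{proof}

\begin{lemma}\label{LmNull}
We have $[\fs,\fu_\Phi]\subseteq\fh\cap\fh^\perp$.
\end{lemma}

\begin{proof}
Let $\fg'=\fu_\Phi\oplus\theta\fu_\Phi$ and $Z=E\cap\fg'$. By Lemmas~\ref{LmSplit}
and~\ref{LmGeneric}~(3), $Z$ is generic and $Z_\infty=E_\infty\cap\fg'$. This space
contains $\fu_\Phi$. Since $\fg'=\fu_\Phi\oplus(\fk\cap\fg')$ and
$E_\infty\cap\fk=\fc$, we get
\[
Z_\infty=\fu_\Phi\oplus(\fc\cap\fg').
\]
This space is normalized by $\fs$. By Lemma~\ref{LmGeneric}~(2), so is $Z$.

Let $\fd=[\fs,Z]\subseteq E$. It is the part of $Z$ in the summand $[\fs,\fg]$ of
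the $\fr$-invariant decomposition $\fg=[\fs,\fg]\oplus\fz(\fs)$, so
$\fd_\infty=[\fs,\fu_\Phi]$. By isotropy, $B(\fd,E)=0$. Thus $\fd$ is a null
subspace of half dimension in the nondegenerate space $[\fs,\fg']$, and equals its
own orthogonal space there. Isotropy also gives $B([\nu_0,\fd],\fd)=0$, so $\fd$ is
$\nu_0$-invariant. Hence it is $\fr$-invariant, and
$\fd=\fd_\infty=[\fs,\fu_\Phi]$.

We have seen that $\fd\subseteq\fh^\perp$. Apply Lemma~\ref{LmNoCollapse} to the
groups $gHg^{-1}$, noting that $\fd\subseteq\Ad(g)E$. It shows that
$\Ad(g^{-1})(\fd\cap\fg^-)\subseteq\fh$ for a dense set of $g\in S$, hence for all
$g\in S$. The space $\fd\cap\fg^-$ contains all eigenvectors of $\ad v_\fs$ in
$\fd$ with negative eigenvalue. These generate the $\fs$-module $\fd$, which has no
trivial summand. So $\fd\subseteq\fh$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmNoncompact}]
Let $\fu'=[\fg_\Phi,\fu_\Phi]$ and $Y=\fh\cap\fh^\perp\cap\fu'$. The space $Y$ is
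normalized by $\fh\cap\fl_\Phi$. It contains $[\fs,\fu_\Phi]$ by
Lemma~\ref{LmNull}, so it is also normalized by $\fs$. By Lemma~\ref{LmSplit},
$Y_\infty$ is therefore normalized by
$(\fj\cap\fg_\Phi)\oplus\fn_\fs=\fn\cap\fg_\Phi$. Under this algebra, the
$\fg_\Phi$-module $\fu'$ is generated by its lowest weight vectors. It has no
trivial summand and $\fg_\Phi$ has no compact ideal, so the lowest weights are
nonzero on $\fa_\fs$. The lowest weight vectors thus lie in
$[\fs,\fu_\Phi]\subseteq Y_\infty$. Hence $Y_\infty=\fu'$, and $Y=\fu'$ by
dimension.

Let $\Psi$ be the union of $\Phi$ and the set of simple roots orthogonal to
$\Phi$. Let $\fq=\fl\oplus\fu$ be the standard parabolic subalgebra belonging
to~$\Psi$. Then
\[
\fl=\fl_0\oplus\fg_1\oplus\dots\oplus\fg_l,\qquad \fl_0=\fl\cap\fz(\fg_\Phi),
\]
is an orthogonal sum of $\theta$-invariant ideals, with $\nu_0\subseteq\fl_0$. The
space $\fu'=[\fg_\Phi,\fu]$ is $\fl$-invariant and contains $\fg_\beta$ for all
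$\beta\in\Delta\setminus\Psi$. The subalgebra it generates is thus an ideal of
$\fn$ which contains these root spaces and lies in $\fu$, so it equals $\fu$. Since
$\fh\cap\fh^\perp$ is a subalgebra containing $\fu'$, we obtain
\[
\fu\subseteq\fh\subseteq\fu^\perp=\fq,\qquad\text{that is,}\qquad
\fh=(\fh\cap\fl)\oplus\fu .
\]

Let $\fh_0,\fh_1,\dots,\fh_l$ be the projections of $\fh\cap\fl$ to
$\fl_0,\fg_1,\dots,\fg_l$. They are orthogonal to
$\fr=\nu_0\oplus\fs_1\oplus\dots\oplus\fs_l$. So
$\fh_0\oplus\dots\oplus\fh_l\oplus\fu$ is a subalgebra which contains $\fh$ and lies
in $W$. By~\eqref{Full} it equals $\fh$. Hence $H=H_0H_1\cdots H_l\,U$, where $H_i$
is the connected group of $\fh_i$. It is closed, being the identity component of
the intersection of $H$ with the connected group of $\fl_0$ or $\fg_i$.

The decomposition of $\fl$ splits $L\cdot o=M_0\times\dots\times M_l$, and
$\Sigma=\Sigma_0\times\dots\times\Sigma_l$ with
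$\Sigma_i=\exp(\nu_i)\cdot o\subseteq M_i$. Each $U$-orbit meets $L\cdot o$ exactly
once, so each $H$-orbit meets $L\cdot o$ in a product of $H_i$-orbits. Therefore
$\Sigma_i$ is a section for the action of $H_i$ on $M_i$. The section $\Sigma_0$ is
flat. For $i\ge1$, Proposition~\ref{PropSections} shows that either $\fs_i=\fg_i$,
in which case $\fh_i=0$, or $M_i$ has rank one and $\Sigma_i$ has constant
curvature.
\end{proof}

\end{document}
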